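\documentclass[a4paper]{article}
\usepackage[top=2cm,bottom=2cm,left=3cm,right=3cm]{geometry}
\usepackage{amsmath,amsthm,amssymb,enumitem}
\usepackage[ruled,linesnumbered]{algorithm2e}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}
\DontPrintSemicolon
\SetArgSty{textnormal}

\newtheorem{definition}{Definition}
\newtheorem{problem}[definition]{Problem}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{corollary}[definition]{Corollary}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\FF}{\mathbb{F}}
\DeclareMathOperator{\cl}{cl}
\DeclareMathOperator{\spn}{span}

\title{A Fixed-Parameter Algorithm for Maximum\\ Totally Unimodular and Network Submatrices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Given a matrix and an integer $k$, we ask for at most $k$ rows and columns whose removal leaves a totally unimodular matrix.
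This NP-hard problem is central to exploiting total unimodularity in mixed-integer programming.
Existing methods are greedy, handle only special cases, or enumerate $n^{k}$ sets, where $n$ is the number of rows and columns.
We give a randomized algorithm that solves it in time $f(k)\,n^{O(1)}$.
The same holds for network, graphic and regular submatrices, also when rows and columns have costs or may not be removed.
Consequently, integer programming is randomized fixed-parameter tractable in the number of columns that separate the constraint matrix from total unimodularity, even if these columns are unknown.
The key structural result is that the union of all inclusion-wise minimal solutions of size at most $k$ has branch-width bounded in terms of $k$.
Because of it, the algorithm can discard rows and columns at random and never has to certify that one is irrelevant.
\end{abstract}

\section{Introduction}

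Many of the integer programs that can be solved efficiently owe this to their constraint matrix.
A matrix is \emph{totally unimodular} if all its square submatrices have determinant $0$ or $\pm1$, and such matrices define integral polyhedra for all integral right-hand sides~\cite{HK}.
The main examples come from graphs.
Given a digraph with a spanning forest, its \emph{network matrix} has a row for each forest arc and a column for each other arc.
The column is the signed incidence vector of the forest path between the ends of that arc.
A binary matrix is \emph{graphic} if it is the support of a network matrix, and \emph{regular} if it is the support of a totally unimodular matrix.

A constraint matrix often belongs to one of these four classes only after some constraints or variables have been set aside.
We call the rows and columns of a matrix $A$ its \emph{lines}, and write $A-Y$ for the matrix obtained by removing a set $Y$ of lines.
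Fix one of the four classes, $\cC$.
We call $Y$ a \emph{deletion set} if $A-Y\in\cC$.

\begin{problem}\label{prob}
Given a matrix $A$ with $n$ lines, a set $U$ of lines with nonnegative costs, and an integer $k$, find a cheapest deletion set $Y\subseteq U$ with $|Y|\le k$, or decide that there is none.
\end{problem}

With unit costs this is the search for a submatrix in $\cC$ with as many lines as possible, which is NP-hard~\cite{Bar}.

\paragraph{Related problems.}
Suppose that removing $k$ columns makes the matrix of an integer program totally unimodular.
Then only the $k$ corresponding variables need integrality constraints.
Van der Hulst and Walter~\cite{HW2} study this effect as \emph{implied integrality}, and their detection method is part of the solver SCIP~\cite{SCIP}.
Related reformulations appear in~\cite{BHWZ,Shi}.
Aprile et al.~\cite{Apr} solve integer programs with bounded subdeterminants whose matrix is a transposed network matrix up to a constant number of lines.

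Problem~\ref{prob} also contains well-known graph problems.
For a vertex-edge incidence matrix, removing rows to reach total unimodularity is the odd cycle transversal problem, which Reed, Smith and Vetta~\cite{RSV} proved fixed-parameter tractable.
Removing rows from a transposed graphic matrix to make it graphic means making a graph planar by deleting edges outside a given spanning forest.

\paragraph{Known methods.}
The case $k=0$ is well understood.
Graphic and network matrices can be recognized in almost linear time~\cite{BW,Fuj}.
Seymour's decomposition theorem~\cite{Sey} gives polynomial-time tests for regularity and total unimodularity~\cite{Tru90}.
Van der Hulst and Walter~\cite{HW1} gave a row-wise algorithm for graph realization.
Together with the column-wise algorithm of~\cite{BW}, it produces graphic submatrices that are maximal under inclusion, though not necessarily of maximum size.
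There is also a long line of heuristics for extracting networks from linear programs, see for instance~\cite{BF}.
Gutin, Karapetyan and Razgon~\cite{GKR} give a fixed-parameter algorithm for removing rows so that, after scaling rows by $\pm 1$, each column has at most one $+1$ and one $-1$.
These are the network matrices whose tree is a star.

\paragraph{Research gap.}
To our knowledge, the best exact method known for Problem~\ref{prob} takes time $n^{k+O(1)}$, for each of the four classes.
Two obstacles stand in the way of the usual techniques.
Minimal violating submatrices can be arbitrarily large, so one cannot branch on their lines.
Moreover, the input comes with no graph in which to look for an irrelevant vertex in the sense of Robertson and Seymour~\cite{RS}.
A realization exists only once the right lines have been removed, and it depends on which lines these are.

\paragraph{Contribution and outline.}
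For each of the four classes we give a randomized algorithm that solves Problem~\ref{prob} in time $f(k)\,n^{O(1)}$, where $f$ is computable and the exponent is an absolute constant (Theorem~\ref{thm_main}).
Corollary~\ref{cor_ip} gives the consequence for integer programming.
Section~\ref{sec_sep} collects tools on connectivity, and Section~\ref{sec_high} outlines the algorithm.
In Sections~\ref{sec_graphic} and~\ref{sec_regular} we study deletion sets of size one, and in Section~\ref{sec_minimal} those of size $k$.
Section~\ref{sec_find} shows how to find separations along which an instance can be reduced.
Section~\ref{sec_overall} contains the complete algorithm, and Section~\ref{sec_disc} discusses its limits.

\section{Separations and connectivity}\label{sec_sep}

We refer to~\cite{Oxl,TruBook} for standard matroid theory.
Let $A$ be a matrix over $\FF_2$ or $\FF_3$ with set of lines $E=E(A)$, and write $A[X]=A-(E\setminus X)$.
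Let $M(A)$ be the matroid on $E$ represented by $[I\mid A]$.
Removing a row contracts an element of $M(A)$, and removing a column deletes one.

Binary matroids are uniquely representable over every field over which they are representable.
Hence a $\{0,\pm1\}$-matrix is totally unimodular (resp.\ a network matrix) if and only if its matroid over $\FF_3$ is regular (resp.\ graphic).
From now on, $\cC$ therefore denotes the class of matrices over $\FF_2$, or over $\FF_3$, whose matroid is graphic, or is regular.
Membership in $\cC$ can be tested in polynomial time.
By Tutte's theorems, all excluded minors have at most $10$ elements.

Let $\tilde A=\left[\begin{smallmatrix}0&A\\A^{\intercal}&0\end{smallmatrix}\right]$, whose rows and columns are both indexed by $E$.
The rank $\lambda(X)$ of the block $\tilde A[X,E\setminus X]$ equals $r(X)+r(E\setminus X)-r(E)$, the connectivity function of $M(A)$.
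It is symmetric and submodular, and deleting or contracting one element lowers it by at most one.
For disjoint sets $S,S'$ let
\[
\kappa(S,S')=\min\{\lambda(X): S\subseteq X\subseteq E\setminus S'\}.
\]
Subscripts indicate the matrix or matroid when necessary.

\begin{definition}[linked sets]
A set $W\subseteq E$ is \emph{$d$-linked} if $\min\{|W\cap X|,|W\setminus X|\}\le\lambda(X)+d$ for all $X\subseteq E$.
\end{definition}

Subsets of a $d$-linked set are $d$-linked.
After $j$ elements are deleted or contracted, what remains of a $d$-linked set is $(d+j)$-linked.
A set without large linked subsets can be decomposed.

\begin{lemma}\label{lem_tree}
Let $R\subseteq E$ with $|R|\ge2$ contain no $0$-linked set of size $w$.
\begin{enumerate}[label=(\alph*)]
\item There is a tree with leaf set $R$ and inner degrees $3$ such that each edge splits the leaves into sets $S$ and $R\setminus S$ with $\kappa(S,R\setminus S)\le w$.
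\item There is a set $X$ with $\lambda(X)\le w$ and $|R\cap X|,|R\setminus X|\ge|R|/3$.
In particular, if $R$ is $d$-linked then $|R|\le3(w+d)$.
\item If $Z\subseteq E$, $s\ge1$ and $|R|\ge4s(|Z|+1)$, then some $X\subseteq E\setminus Z$ has $\lambda(X)\le2w$ and $|R\cap X|\ge s$.
\end{enumerate}
\end{lemma}

\begin{proof}
Oum and Seymour~\cite[Section~5]{OS} proved the following for an integer-valued symmetric submodular function that is $0$ on $\emptyset$ and at most $1$ on singletons: if it has no $0$-linked set of size $w$, then it has branch-width at most $w$.
Applied to $S\mapsto\kappa(S,R\setminus S)$, this is~(a).
Some edge of the tree has a third of the leaves on each side, which gives~(b).

For (c), root the tree at a leaf and repeatedly cut off a lowest subtree that has at least $s$ remaining leaves.
Each such part has at most $2s$ leaves, so there are at least $2|Z|+1$ parts.
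The parts and the remainder form a tree, so at least half of the parts are incident with at most two cut edges.
Their leaf sets $S_i$ satisfy $\kappa(S_i,R\setminus S_i)\le2w$.
Let $X_i\supseteq S_i$ be the smallest set attaining this minimum.
Since $\lambda(X_i\setminus X_j)+\lambda(X_j\setminus X_i)\le\lambda(X_i)+\lambda(X_j)$, the sets $X_i$ are pairwise disjoint.
One of them misses $Z$.
\end{proof}

\begin{lemma}\label{lem_kappa}
Let $W$ be $d$-linked.
There are at most $2(\kappa(S,S')+d)+1$ elements of $W\setminus(S\cup S')$ whose deletion or contraction lowers $\kappa(S,S')$.
\end{lemma}

\begin{proof}
The sets attaining $\kappa(S,S')$ form a lattice.
For each element $e$ as in the statement, the lattice contains two sets $X\not\ni e$ and $X\cup\{e\}$.
Take a maximal chain in the lattice, with $e\in X_{i+1}\setminus X_i$ for consecutive members $X_i,X_{i+1}$.
Intersecting the two sets with $X_{i+1}$ and adding $X_i$ shows that $X_{i+1}=X_i\cup\{e\}$.
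So some member of the chain splits these elements evenly, and the bound follows.
\end{proof}

Let $\varphi$ be a nonnegative integer-valued submodular function.
A set is \emph{closed} if all its proper supersets have a larger value.
Let $\cl(S)$ be the largest minimizer of $\varphi$ among the supersets of $S$.
It is closed and satisfies $\varphi(\cl(S))\le\varphi(S)$.

\begin{lemma}\label{lem_chain}
\begin{enumerate}[label=(\alph*)]
\item Every closed superset of $S$ contains $\cl(S)$. Hence intersections of closed sets are closed.
\item If $C_0\subseteq\dots\subseteq C_m$ are closed, then any set $X$ meets at most $\varphi(X)$ of the sets $C_{i+1}\setminus C_i$.
\end{enumerate}
\end{lemma}

\begin{proof}
For closed $C$ we have $\varphi(X\cap C)\le\varphi(X)+\varphi(C)-\varphi(X\cup C)\le\varphi(X)$, and the second inequality is strict unless $X\subseteq C$.
Taking $X=\cl(S)$ gives~(a).
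It also follows that $\varphi(X\cap C_0)\le\dots\le\varphi(X\cap C_m)\le\varphi(X)$, with a strict increase whenever $X$ meets $C_{i+1}\setminus C_i$.
\end{proof}

For a matrix and a set $Z$ of lines we will use the function
\[
\mu_Z(X)=\lambda(X)+|X\cap Z|.
\]
A \emph{witness} of $C$ is a set of $\lambda(C)$ lines outside $C$ that index a column basis of $\tilde A[C,E\setminus C]$.
To \emph{expand} a closed set $C$ means to add a witness and take the closure with respect to $\mu_Z$.
An expansion at most triples $\mu_Z$, and it can be computed in polynomial time by submodular minimization~\cite{GLS}.

\section{High-level algorithm}\label{sec_high}

Call a line \emph{relevant} if it lies in an inclusion-wise minimal deletion set of size at most $k+1$.
Removing any other line does not change the solutions of size at most $k$.
Suppose that there are never more than $r$ relevant lines, and remove uniformly random lines one after another.
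Then the first relevant line that is removed belongs to an optimal solution with probability at least $1/r$.
We cannot see when this happens.
However, if we stop at a suitable random time, then with probability $\Omega(1/r^2)$ exactly one relevant line has been removed and it is a correct one.
A single recursive call with budget $k-1$ then completes the solution.
The spirit is that of Karger's contraction algorithm~\cite{Kar}.

To keep $r$ small, we prove that the relevant lines contain no large linked set.
This is an analogue of the treewidth reduction theorem for small separators in graphs~\cite{MOR}.
If there are many relevant lines, then Lemma~\ref{lem_tree} puts many of them on the small side of a separation of bounded rank.
We solve that side recursively and declare most of its lines non-removable.
This step follows the \emph{recursive understanding} technique~\cite{KT,CCHPP}.
It brings $r$ down to roughly $n^{1/k}$ with a recursion of depth $2k$, so the total cost of the repetitions is a fixed power of $n$.

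\section{Critical elements for graphic matroids}\label{sec_graphic}

An element $e$ of a matroid $M$ is \emph{critical} for a minor-closed class if $M$ is not in the class but $M\backslash e$ or $M/e$ is.
We fix one such operation and write $M\circ e$ for its result.
Matroids in which \emph{every} element is critical were studied by Truemper~\cite{Tru92} for regularity and by Kingan and Lemos~\cite{KL} for graphicness.
We need information on the critical elements of an arbitrary matroid.

\begin{proposition}\label{prop_graphic}
There is a constant $\theta$ such that no $3$-connected binary matroid has a $0$-linked set of $\theta$ elements that are critical for the class of graphic matroids.
\end{proposition}

The proof uses signed graphs, that is, graphs with a distinguished edge set $\Sigma$.
A path or cycle is \emph{odd} if it has an odd number of edges in $\Sigma$, and a subgraph is \emph{balanced} if it has no odd cycle.
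\emph{Resigning} replaces $\Sigma$ by its symmetric difference with a cut.
It can make $\Sigma$ disjoint from any given balanced subgraph.

\begin{lemma}\label{lem_theta}
Let $D$ be an odd cycle of a signed graph $H$, and let $x,y$ be vertices that lie on all odd cycles.
Then no path of $H-\{x,y\}$ joins the two arcs of $D-\{x,y\}$.
\end{lemma}

\begin{proof}
A shortest such path forms two further cycles with $D$.
One of them is odd, and each misses $x$ or $y$.
\end{proof}

In the rest of this section, $M$ is a $3$-connected binary matroid with a $0$-linked set $W$ of critical elements.
\emph{Bounded} means at most an absolute constant.
Finitely many such constants occur, and we derive a contradiction when $|W|$ is large compared with them.

After halving $W$, the operation $\circ$ is the same for all its elements.
Fix $c\in W$ and let $G$ be a $2$-connected graph that realizes $M\circ c$.
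The set $W\setminus\{c\}$ is $1$-linked in $M(G)$, so it has boundedly many edges in each parallel class.
We may therefore replace $W$ by a large subset of $W\setminus\{c\}$ that forms a matching or a star in $G$.
The \emph{private ends} of $a\in W$ are its ends, except for the center in the case of a star.
They form a set $T_a$.
Let $Z$ contain one private end of each $a\in W$.

For a vertex set $C$ with neighborhood $N(C)$, the set of edges with an end in $C$ has $\lambda\le|N(C)|$.
Hence
\begin{equation}\label{eq_gap}
\min\{|Z\cap C|,|Z\setminus C|\}\le2|N(C)|+O(1).
\end{equation}
This remains true in every \emph{derived graph}, by which we mean $G\backslash a$ or $G/a$ for $a\in W$, or $G$ with boundedly many vertices deleted.
Call $C$ \emph{small} if $|Z\cap C|<|Z|/2$.
A small set with a bounded neighborhood is incident with boundedly many edges of $W$.

Let $H$ be a derived graph.
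By~\eqref{eq_gap}, uniting small sets one at a time yields a small set as long as all neighborhoods involved are bounded.
So one component of $H$ is not small.
Orient each edge of its block tree away from the small side.
The orientation leads to a block, the \emph{main block} of $H$.
In the same way, the decomposition of that block into $3$-connected components (its SPQR-tree, see~\cite{HW1}) leads to a simple $3$-connected graph, the \emph{torso} of $H$.
Indeed, the orientations cannot lead to a cut vertex, a parallel node or a series node, since the branches at these can be united one at a time.
We call the vertex set of the torso the \emph{core}.
The following facts are immediate from the two decompositions.
\begin{itemize}
\item The main block arises from the torso by replacing each edge $uv$ by a \emph{piece}: a graph with terminals $u,v$ that becomes $2$-connected when an edge $uv$ is added.
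\item The components outside the main block (resp.\ the core) are small and have at most one neighbor (resp.\ two neighbors).
Conversely, a small connected set with at most one neighbor (resp.\ two neighbors) misses the main block (resp.\ the core).
\item In particular, the main block and the core can only shrink when we pass to a derived subgraph.
Note that $G-T_a$ is a subgraph of both $G\backslash a$ and $G/a$.
\end{itemize}
Since $H$ contains a subdivision of its torso, Whitney's theorem~\cite{Whi} implies the following \emph{rigidity} property.
For every graph $H'$ with $M(H')=M(H)$ there is an injection $x\mapsto x'$ from the core of $H$ to $V(H')$ such that the matroids remain equal when edges $xy$ are added to $H$ and edges $x'y'$ to $H'$.

\begin{lemma}\label{lem_generic}
For every vertex $x$ of a derived graph $H$ there are boundedly many edges of $W$, called \emph{exceptional for $x$}, with the following property.
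Let $X$ consist of at most $8$ private ends of other edges.
If $x$ lies in the core (resp.\ main block) of $H$, then it lies in the core (resp.\ main block) of $H-X$.
\end{lemma}

\begin{proof}
Let $\mathcal K$ be the family of small connected sets $C\ni x$ with $|N(C)|\le10$.
By~\eqref{eq_gap}, the submodular function $\varphi(C)=|N(C)|+|C\cap Z|$ is at most a constant $b$ on $\mathcal K$.
We claim that a single set $C^\star$ with bounded $\varphi$ contains all members of $\mathcal K$.
If $\mathcal K$ is empty, take $C^\star=\emptyset$.
Otherwise let $C_0$ be the closure of one member.
Given $C_i$, add one member of $\mathcal K$ through each vertex of $N(C_i)$ that lies in some member, and let $C_{i+1}$ be the closure.
Then $\varphi(C_{i+1})\le(b+1)\varphi(C_i)$.
A member of $\mathcal K$ that is not contained in $C_i$ meets $N(C_i)$, and hence $C_{i+1}\setminus C_i$.
By Lemma~\ref{lem_chain}, we can take $C^\star=C_b$.

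Call an edge exceptional if it has a private end in $C^\star\cup N(C^\star)\cup\{x\}$.
A small connected set $C\ni x$ with at most two neighbors in $H-X$ belongs to $\mathcal K$.
So it has no neighbor in $X$, and its neighborhoods in $H$ and in $H-X$ agree.
\end{proof}

\begin{lemma}\label{lem_del}
The operation $\circ$ is not deletion.
\end{lemma}

\begin{proof}
Suppose it is.
Represent $M$ by the incidence vectors of the edges of $G$, together with a vector for $c$ whose support $S_0\subseteq V(G)$ has even size.

We first locate $S_0$.
Take any $a\in W$.
The blocks of $G\backslash a$ form a path, so contracting all but the main block changes $c$ in at most two vertices of that block.
Next contract every piece onto its two terminals, keeping one edge.
The result is a graphic matroid consisting of the torso and $c$.
By rigidity, $c$ now has weight at most $2$.
If a piece has an inner vertex in the support of $c$, then we can split an $st$-ordering of the piece just before or just after that vertex.
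The two contractions give vectors that differ by the incidence vector of the torso edge.
An affine space of binary vectors of weight at most $2$ has dimension at most $2$, so there are at most three such pieces.
Hence $S_0\subseteq C_0\cup S_1$, where $C_0$ is small and both $N_G(C_0)$ and $S_1$ are bounded.

Let $C$ be the union of $C_0$ and the components outside the core of $G$ that meet $N(C_0)\cup S_1$.
Then $C$ is small, and $S=N(C)\cup(S_0\setminus C)$ is a bounded subset of the core of $G$.
Now choose $a\in W$ with no end in $C$ and not exceptional for any vertex of $S$.
Then $S$ lies in the core of $G\backslash a$.
Let $K$ be a complete graph of new edges on $S$.
By rigidity, $K$ can be added to a realization of $M\backslash a$ as a complete graph on a copy of $S$.
In the resulting graph keep only $K$, $c$ and the edges that have an end in $C$ in $G$, and glue $G-C$ to it along $S$.

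The vectors of the kept elements are supported on $C\cup S$, and those of $G-C$ are supported outside $C$.
So every cycle of $M$ extended by $K$ is the sum of a cycle of the kept part and a cycle of $(G-C)\cup K$.
The same holds in the glued graph.
Thus $M$ is graphic, a contradiction.
\end{proof}

\begin{lemma}\label{lem_con}
The operation $\circ$ is not contraction.
\end{lemma}

\begin{proof}
Suppose it is.
Represent $M$ by the incidence vectors of $G$ with one extra coordinate, whose unit vector represents $c$.
Let $\Sigma$ be the set of edges with a $1$ in that coordinate.
A matroid of this form is graphic if and only if some realization of its contraction by $c$ has a vertex that lies on all odd cycles.
Indeed, contracting $c$ creates such a vertex, and conversely such a vertex can be split; compare the splittable vertices of~\cite{HW1}.

Let $H$ arise from $G$ by deleting boundedly many vertices.
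A piece with an odd cycle contains paths of both parities between its terminals.
The \emph{signed torso} of $H$ has two parallel edges of opposite parity for each such piece, and one edge of the appropriate parity for every other piece.
A core vertex $z$ \emph{blocks} $H$ if it lies on all odd cycles of the signed torso.
Equivalently, the main block of $H-z$, which is the union of the pieces not incident with $z$, is balanced.

\medskip\noindent
\textbf{Step 1: for every $a\in W$, some vertex $z_a$ blocks $G-T_a$.}
The signed torso of $G-T_a$, together with $c$, is a minor of the graphic matroid $M/a$.
By Whitney's theorem it is the only realization of its cycle matroid, so it has a vertex on all odd cycles.

\medskip\noindent
\textbf{Step 2: imbalance persists.}
Let $H$ be $G$ or $G-v$ for a vertex $v$, and suppose that its main block is unbalanced.
We claim that boundedly many edges of $W$ can be excluded so that the main block of $H-X$ is unbalanced whenever $X$ consists of at most $8$ private ends of other edges.

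By Step~1 there is a set $X_0$ of at most three vertices such that the main block $B$ of $H-X_0$ is balanced.
Resign so that $B$ misses $\Sigma$.
The main block of $H$ is $2$-connected and unbalanced, and it contains $B$.
So it contains an odd path $L$ with distinct ends $x,y\in V(B)$ and no other vertex in $B$.
The inner vertices of $L$ lie in $X_0$ and in at most four components of $H-X_0-V(B)$.
These are small and have bounded neighborhoods, so boundedly many edges of $W$ have a private end on $L$.
Exclude them, and exclude the edges that are exceptional for $x$ or $y$ in $H-X_0$.
Then $x$ and $y$ lie in the main block $B'\subseteq B$ of $H-X_0-X$.
The graph $B'\cup L$ is $2$-connected and unbalanced, and it lies in the main block of $H-X$.

\medskip\noindent
\textbf{Step 3: some vertex $v$ blocks $G$.}
If one vertex $v$ equals $z_a$ for more edges $a$ than Step~2 can exclude, then the main block of $G-v$ is balanced, as required.
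Otherwise there are many edges $a$ with distinct vertices $z_a$.
The graph $G$ is unbalanced because $c$ is not a coloop.
Discard the edges that Step~2 excludes for $H=G$.
A digraph of bounded outdegree has a large independent set.
So we can choose $a_1,\dots,a_4$ such that, for $i\ne j$, the edge $a_j$ is not exceptional for $z_{a_i}$ in $G-T_{a_i}$.
Then all four vertices $z_{a_i}$ block $G-\bigcup_iT_{a_i}$, whose signed torso has an odd cycle.
By Lemma~\ref{lem_theta}, two of the four separate the other two in the torso.
This contradicts its $3$-connectivity.

\medskip\noindent
\textbf{Step 4: the pieces at $v$ can be repaired.}
Resign so that $\Sigma$ lies in the pieces at $v$.
Let $P$ be a piece with terminals $u,v$ that contains an odd cycle.
There is also an odd cycle $D$ that is edge-disjoint from $P$, since otherwise $E(P)\cup\{c\}$ would be a side of a $2$-separation of $M$.
The cycle $D$ uses at most two pieces at $v$.
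Choose $a\in W$ outside these pieces and outside $P$, and not exceptional for $u$ or $v$.
Let $P_a$ be the piece containing $a$, and let $B$ be the main block of $G/a$.
Then $u$ and $v$ are distinct core vertices of $G/a$, and $B$ contains all edges outside $P_a$.
In $G/a$ the edges of $D$ form a union of cycles, one of which is odd.
That cycle is not contained in $P_a$, because $P_a$ misses $\Sigma$ if $D$ uses it.
So $B$ has an odd cycle that is edge-disjoint from $P$.

Since $M/a$ is graphic, $M(B)$ has a realization $B'$ with a vertex $z$ on all odd cycles.
By rigidity we may add an edge $f=uv$ to $B$ and $f=u'v'$ to $B'$.
The sets $E(P)\cup\{f\}$ and $(E(B)\setminus E(P))\cup\{f\}$ are connected in the matroid, and their ranks sum to the rank of $B$ plus one.
Counting vertices shows that their subgraphs in $B'+f$ share only $u'$ and $v'$.
Both contain an odd cycle of $B'$, so $z\in\{u',v'\}$.
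Replace $P$ in $G$ by its realization in $B'$, oriented so that $z$ is placed at $v$.
This does not change $M(G)$.

After all such pieces have been replaced, $v$ lies on every odd cycle.
Thus $M$ is graphic, a contradiction.
\end{proof}

Lemmas~\ref{lem_del} and~\ref{lem_con} prove Proposition~\ref{prop_graphic}.

\section{Critical lines for all four classes}\label{sec_regular}

We now drop the assumption of $3$-connectivity and pass to regular matroids.
The matroid $R_{12}$ is a $3$-sum of $M(K_5\backslash e)$ and $M^*(K_{3,3})$, taken along the triangle of $K_5$ that avoids the ends of $e$.
Its sides $S_1,S_2$ have six elements each and satisfy $\lambda(S_1)=2$.
By inspection, moving any one element to the other side raises $\lambda$ to $3$.
Moreover, each side can be reduced to a copy of the sum triangle by deletions and contractions within that side.

\begin{proposition}[Seymour~\cite{Sey}, see also {\cite[Section~11.3]{TruBook}}]\label{prop_seymour}
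A $3$-connected regular matroid with more than $10$ elements is graphic, is cographic, or has an $R_{12}$ minor.
In a regular matroid, the sides of every $R_{12}$ minor satisfy $\kappa(S_1,S_2)=2$.
\end{proposition}

Reducing a $3$-separation can turn a critical element into a triangle of critical elements.
The next definition allows for this.

\begin{definition}[marking]
A \emph{marking} of a binary matroid is a list of singletons and triangles, called \emph{marks}, all of whose elements are critical.
Marks may overlap or repeat.
Let $m(X)$ be the number of marks with a majority of their elements in $X$.
We require that
\begin{enumerate}[label=(M\arabic*)]
\item $\min\{m(X),m(E\setminus X)\}\le\lambda(X)$ for all $X$, and
\item $m(X)\le2$ for all $X$ of rank at most $2$.
\end{enumerate}
\end{definition}

The singletons of a $0$-linked set of at least six critical elements form a marking.
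The next lemma is a converse.

\begin{lemma}\label{lem_marks}
If a marking has more than $3\theta+2\cdot4^\theta$ marks, then their union $R$ contains a $0$-linked set of size $\theta$.
\end{lemma}

\begin{proof}
Otherwise take the tree of Lemma~\ref{lem_tree}(a).
By (M1), each edge has exactly one side with $m\le\theta$.
Orient the edge away from that side.
By (M2), a sink is an inner node, which partitions $R$ into sets $R_1,R_2,R_3$.
All but $3\theta$ marks are triangles with one element in each $R_i$.
That element lies in $\spn R_i\cap\spn(R\setminus R_i)$, which has dimension at most $\theta$.
So these triangles span at most $4^\theta$ different subspaces, and by (M2) there are at most $2\cdot4^\theta$ of them.
\end{proof}

\begin{lemma}\label{lem_binary}
For the class of graphic matroids and for the class of regular matroids, the number of marks in a marking of a binary matroid is bounded by an absolute constant.
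\end{lemma}

\begin{proof}
Fix a large number of marks, and let $M$ be a smallest matroid with such a marking.
By Lemma~\ref{lem_marks}, the union of the marks contains a large $0$-linked set $W$.

We first describe a reduction.
Let $(P,Q)$ be a partition of $E$ with $m(P)\le\lambda(P)\le2$, and let $\Gamma=\spn P\cap\spn Q$.
An element of $W\cap P$ belongs to a mark with a majority in $P$ or lies in $\Gamma$, so $|W\cap P|\le8$.
Let $T$ consist of one new element for each nonzero vector of $\Gamma$.
Let $M_P$ and $M_Q$ be the matroids on $P\cup T$ and $Q\cup T$.
If both are in the class, then so is $M$, since it is a restriction of their generalized parallel connection along $T$~\cite{Bry}.
We will repeatedly use the following observation.
If deleting and contracting elements of one side leaves $\lambda(P)$ unchanged, then the rest of that side still spans $\Gamma$ and can be contracted onto a basis of $\Gamma$.

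Suppose that $|P|>|T|$ and that
\begin{enumerate}[label=(\roman*)]
\item $M_P$ is in the class, so that $M_Q$ is not;
\item $M_Q$ arises from $M$ by deleting and contracting elements of $P$;
\item if $P$ contains a critical element, then all elements of $T$ are critical in $M_Q$;
\item if $\lambda(P)=2$, then no element of $P$ lies in $\Gamma$.
\end{enumerate}
By (i) and (ii), the critical elements in $Q$ remain critical in $M_Q$.
Replace each mark with a majority in $P$ by $T$.
Any other mark that meets $P$ is a triangle with exactly one element in $P$.
This element lies in $\Gamma$, so $|T|=1$, and we replace it by the element of $T$.

A partition of $Q\cup T$ yields a partition of $E$ if we put $P$ on the side that holds the majority of $T$ (on either side if $T=\emptyset$).
This does not increase $\lambda$ and preserves $m$, so (M1) holds in $M_Q$.
A set of rank at most $2$ holds a majority of at most two marks whose vectors are unchanged, and of at most two others.
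Hence (M1) implies (M2).
This contradicts the minimality of $M$, so no such partition exists.

\medskip\noindent
\textbf{Case 1: $M$ is not $3$-connected.}
If $M$ is disconnected, take a $1$-separation with $m(P)=0$.
Then $M_P$ is a minor of $M\circ w$ for every $w\in W$, and (ii)--(iv) are trivial.
Otherwise take a $2$-separation with $m(P)\le1$.
Every element of $P$ can serve as the single element of $T$ in a minor of $M$, which gives (ii) and (iii).
Fix $q\in Q$.
By Lemma~\ref{lem_kappa}, some $w\in W\cap Q$ has $\kappa_{M\circ w}(P,\{q\})=1$.
Then $M_P$ is a minor of $M\circ w$, which gives~(i).

\medskip\noindent
\textbf{Case 2: $M$ is $3$-connected.}
For the graphic class this contradicts Proposition~\ref{prop_graphic}, so the lemma is proved for that class.
By Lemma~\ref{lem_tree}(b) and duality, a $d$-linked set of any binary matroid contains only $O(d+1)$ elements that are critical for the graphic or the cographic matroids.

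Now consider the regular class.
Choosing elements one at a time, we find a large set $W_1\subseteq W$ such that the minor $M\circ W_1$ is neither graphic nor cographic.
Fix an excluded minor for each of these two classes in $M\circ W_1$.
Let $O\subseteq E\setminus W_1$ be a set of $20$ elements that contains both ground sets.
Repeated use of Lemma~\ref{lem_kappa} gives a set $W_2\subseteq W_1$ of $14$ elements such that all values of $\kappa$ between subsets of $O$ are the same in $M\circ W_2$ and in $M$.
So no $1$-separation of $M\circ W_2$ splits $O$, and each $2$-separation has a side with at most one element of $O$.
Discard the components that miss $O$, and repeatedly reduce such a side to one element, keeping $O$.
This yields a $3$-connected minor that contains $O$.
It retains both excluded minors, since they are $3$-connected.
By Proposition~\ref{prop_seymour}, the regular matroid $M\circ W_2$ has an $R_{12}$ minor with sides $S_1,S_2$.

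Again by Proposition~\ref{prop_seymour}, we have $\kappa_{M\circ w}(S_1,S_2)=2$ for all $w\in W_2$.
Lemma~\ref{lem_kappa} gives $\kappa_M(S_1,S_2)=2$.
By (M1) and symmetry, we may assume that the smallest set $P\supseteq S_1$ attaining this value has $m(P)\le2$.
Its minimality and the properties of $R_{12}$ imply $\lambda(P\setminus\{e\})=3$ for all $e\in P$, which gives~(iv).
Of the operations that produce the $R_{12}$ minor, perform those in $P$, and then reduce $S_1$ to the sum triangle.
This gives~(ii).
Doing the same in $Q$ shows that $M_P$ is a minor of $M\circ w$ for any $w\in W_2\cap Q$, which gives~(i).

Finally, let $e\in P$ be critical.
Since $\lambda_{M\circ e}(P\setminus\{e\})=2$, the matroid $M\circ e$ has a minor consisting of $Q$ and a basis of $\Gamma$.
So $M_Q\backslash t$ is regular for some $t\in T$.
For each other $t'\in T$, the matroid $M_Q/t'$ is a parallel extension of $M_Q\backslash t/t'$ and is therefore regular.
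This gives~(iii).
\end{proof}

\begin{theorem}\label{thm_critical}
There is a constant $g$ such that the following holds for each of the four classes.
If $A\notin\cC$, then the lines $e$ with $A-e\in\cC$ contain no $0$-linked set of size $g$.
\end{theorem}

\begin{proof}
Over $\FF_2$ this follows from Lemma~\ref{lem_binary}.
Let $A$ be a matrix over $\FF_3$ with a large $0$-linked set $W$ of such lines, and let $A_2$ be its binary support.
For $w\in W$ the matrix $A-w$ is totally unimodular, so $M(A-w)=M(A_2-w)$.
In particular, $W$ without one of its lines is $1$-linked in $A_2$.
By the binary case and Lemma~\ref{lem_tree}(b), $A_2$ belongs to the corresponding binary class.
So it has a signing $A'\in\cC$.

Let $H$ be the bipartite graph on $E$ whose edges are the nonzero entries, and let $\Sigma$ be the set of entries in which $A$ and $A'$ differ.
By Camion's theorem~\cite{Cam}, totally unimodular matrices with the same support differ by scaling lines by $-1$.
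Hence $H-w$ is balanced for each $w\in W$.
The graph $H$ is not balanced, since $A\notin\cC$.
Thus $W$ lies on an odd cycle.
Choose two lines of $W$ that divide the others evenly between the two arcs.
By Lemma~\ref{lem_theta}, deleting these two lines leaves a component $X$ of $H$ that contains one arc and misses the other.
Since $\lambda(X)\le2$, the set $W$ is not $0$-linked.
\end{proof}

\section{Minimal deletion sets}\label{sec_minimal}

To pass from single lines to sets of lines, we use that a side of a separation of bounded rank can behave in only boundedly many ways.
Finite-state statements of this kind are standard, see~\cite{Hli}.
We need a version in which the behavior can be computed by a recognition algorithm.

\begin{definition}[contexts, tests, types]
Let $P\subseteq E(A)$ satisfy $\lambda(P)\le K$, and let $V$ be the column space of $\tilde A[P,E\setminus P]$.
A \emph{context} for $P$ in $A$ is a matrix $B$ whose rows and columns include those in $P$, such that all columns of
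\[
\tilde B[P,P]-\tilde A[P,P]\qquad\text{and}\qquad\tilde B[P,E(B)\setminus P]
\]
lie in $V$.
A \emph{test} is a context with at most $K+20$ lines outside $P$.
The \emph{type} $\tau(Y)$ of $Y\subseteq P$ is the set of tests $B$ with $B-Y\in\cC$.
\end{definition}

Every submatrix of $A$ that contains $P$ is a context.
Up to the names of the outside lines, the number of tests is at most some computable $t(K)$.
The tests can be listed, and a type can be computed, in time $t(K)\,(n+K)^{O(1)}$.

\begin{lemma}\label{lem_exchange}
Let $Y,Y'\subseteq P$ satisfy $\tau(Y)\subseteq\tau(Y')$, and let $B$ be a context.
If $B-Y\in\cC$, then $B-Y'\in\cC$.
\end{lemma}

\begin{proof}
Suppose that $B-Y'\notin\cC$.
Then $M(B-Y')/C\backslash D$ is an excluded minor for some independent set $C$ and coindependent set $D$.
Its ground set $O$ has at most $10$ elements.
Call a line outside $P$ \emph{misplaced} if it is a column in $C$ or a row in $D$.
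While a misplaced row and a misplaced column meet in a nonzero entry, pivot on that entry.
This repairs both lines, keeps $B$ a context, and changes neither $M(B-Y)$ nor $M(B-Y')$.

At the end, the misplaced columns are linearly independent on the rows outside $C$ and vanish on the misplaced rows.
So they are linearly independent on the rows in $P\cup O$.
The dual statement holds for the misplaced rows.
Hence at most $\dim V+|O|\le K+10$ lines are misplaced.
Remove all lines outside $P\cup O$ that are not misplaced.
The result is a test $B'$, and $M(B'-Y')$ still has the excluded minor.
On the other hand, $M(B'-Y)$ is a minor of $M(B-Y)$.
So $B'\in\tau(Y)\setminus\tau(Y')$, a contradiction.
\end{proof}

\begin{lemma}\label{lem_hit}
Let $A\notin\cC$ and let $Z$ be $d$-linked.
Then there is a set $X$ that meets every deletion set of size at most $k$, with $\mu_Z(X)$ bounded by a computable function of $k$ and $d$.
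\end{lemma}

\begin{proof}
Put $p=3(2^{t(g)}+1)$ and $h=2g+3kp+d+1$.
Starting from $\cl(\emptyset)$, we build a chain of closed sets in $p$ rounds.
In round $i$, we stop if the current set meets all deletion sets of size at most $k$.
Otherwise we take one that it misses, $Y_i$, add it and take the closure.
Then we expand $h$ times.
The values of $\mu_Z$ along the chain are bounded as required, so it suffices to show that the process stops.

Suppose it does not.
For $i=1,\dots,p$, remove the lines of $Y_i$ one at a time, and halt just before the first line $y_i$ whose removal would put the matrix in $\cC$.
Let $D$ be the set of removed lines and let $A'=A-D$.
Then $A'\notin\cC$, and $A'-y_i\in\cC$ for all $i$.
By Theorem~\ref{thm_critical} and Lemma~\ref{lem_tree}(b), there is a partition $(P,Q)$ of $E\setminus D$ with $\lambda_{A'}(P)\le g$ and at least $p/3$ of the lines $y_i$ on each side.
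Assume $|P\cap Z|\le|Q\cap Z|$.
Since $|D|\le kp$, we have $\lambda_A(P\cup D)\le g+kp$ and $|P\cap Z|\le g+kp+d$.
Hence $\mu_Z(P\cup D)<h$.

By Lemma~\ref{lem_chain}, some expansion in round $i$ adds no line of $P\cup D$.
Let $C_i$ be the set that is expanded there, and put $P_i=P\cap C_i$.
The witness of $C_i$ lies in $Q$.
Therefore every line of $P\setminus P_i$ agrees on $P_i$ with a linear combination of lines of $Q$.

Consider types for $P$ in $A'$.
There are indices $i<j$ with $y_j\in P$ and $\tau(P\setminus P_i)=\tau(P\setminus P_j)$.
Note that $y_j\in P_j\setminus P_i$.
Build a context $B$ by adding to $A'$ a copy of every line $e\in P\setminus P_j$.
On $P$, the copy is a linear combination of lines of $Q$ that agrees with $e$ on $P_j$.
Its entries with $Q$ and with the other copies are those of $e$.
Then $B-(P\setminus P_j)$ is a copy of $A'\notin\cC$, while $B-(P\setminus P_i)$ is a copy of $A'-(P_j\setminus P_i)\in\cC$.
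This contradicts Lemma~\ref{lem_exchange}.
\end{proof}

Let $R_k(A)$ be the union of all inclusion-wise minimal deletion sets of $A$ of size at most $k$.
We can now prove the main structural result.

\begin{theorem}\label{thm_width}
There is a computable function $w$ such that, for every matrix $A$, the set $R_k(A)$ contains no $0$-linked set of size $w(k)$.
\end{theorem}

\begin{proof}
We show by induction on $k$ that for every $d$-linked set $Z$ some set $X^\star\supseteq R_k(A)$ satisfies $\mu_Z(X^\star)\le b(k,d)$, where $b$ is computable.
For a $0$-linked set $Z\subseteq R_k(A)$ this gives $|Z|\le b(k,0)$.

If $k=0$ or $A\in\cC$, then $R_k(A)$ is empty.
Otherwise take $X$ from Lemma~\ref{lem_hit}.
Among the subsets of $X$ of size at most $k$, choose one representative of each type.
Let $Y$ be a minimal deletion set with $|Y|\le k$, and let $Y_0$ represent the type of $Y\cap X$.
Apply Lemma~\ref{lem_exchange} to the contexts $A-Y'$ with $Y'\subseteq Y\setminus X$.
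It shows that $Y\setminus X$ is a minimal deletion set of $A-Y_0$, and this set has at most $k-1$ lines.
Hence
\[
R_k(A)\subseteq X\cup\bigcup_{Y_0}R_{k-1}(A-Y_0).
\]
The set $Z\setminus Y_0$ is $(d+k)$-linked in $A-Y_0$.
By induction, $R_{k-1}(A-Y_0)$ lies in a set whose $\mu_Z$-value in $A$ is at most $b(k-1,d+k)+k$.
The number of representatives is bounded in terms of $k$ and $d$, and $\mu_Z$ is subadditive.
\end{proof}

\section{Finding separations}\label{sec_find}

Theorem~\ref{thm_width} guarantees useful separations, but guessing a witness for a separation of rank $K$ would cost a factor of $n^K$.
We show that it is enough to guess two lines.
Fix a matrix, sets of lines $U$ and $Z$, and an integer $K$.
For distinct $u,u'\in U$, let $C_K(u,u')$ be obtained from $\cl(\{u,u'\})$ by $K+1$ expansions, with arbitrary witnesses.
Then $\mu_Z(C_K(u,u'))\le4\cdot3^{K+1}$.

\begin{lemma}\label{lem_find}
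There is a computable function $s$ with the following property.
If some set $P$ satisfies $\mu_Z(P)\le K$ and $|P\cap U|\ge s(K,q)$, then $|C_K(u,u')\cap U|\ge q$ for some $u,u'\in U$.
\end{lemma}

\begin{proof}
Suppose that there is no such pair.
We may assume that $P$ is closed.
Then a strictly increasing chain of closed subsets of $P$ has at most $K+1$ members.
For $x,x'\in P$, let $\Delta(x,x')$ be the set of positions in which rows $x$ and $x'$ of $\tilde A$ differ.
Call $x$ and $x'$ \emph{twins} if $\Delta(x,x')\subseteq P$.
There are at most $3^K$ classes of twins.

Let $u_1,u_2,\dots$ be the lines of $P\cap U$.
By Lemma~\ref{lem_chain}, one of the expansions that produce $C_K(u_i,u_j)$ starts from a closed set $C$ whose witness misses $P$.
Twins in $C$ agree on this witness, and hence everywhere outside $C$.
So $F_{ij}=C\cap P$ is a closed set that contains $u_i$ and $u_j$, and it contains $\Delta(x,x')$ for all twins $x,x'\in F_{ij}$.
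It has fewer than $q$ lines of $U$.

Call a family of closed sets $S_i\ni u_i$, for $i$ in some index set, \emph{good} if $S_i\cup S_j\subseteq F_{ij}$ whenever $i\ne j$.
The sets $\cl(\{u_i\})$ form a good family.
We show that a sufficiently large good family has a subfamily of any prescribed size whose members can all be strictly enlarged to form a good family.
Doing this $K+1$ times contradicts the bound on chains.
All bounds come from the pigeonhole principle and Ramsey's theorem, so $s$ is computable.

Each set occurs fewer than $q$ times in a good family, so we may assume that the $S_i$ are distinct.
Choose an ordered row basis $x_i^1,x_i^2,\dots$ of $\tilde A[S_i,E\setminus S_i]$.
It has at most $K$ members.
After passing to a subfamily, the sets $S_i\cap Z$ coincide, the bases have the same size, and $x_i^l$ and $x_j^l$ are twins for all $i,j,l$.
Suppose that $\Delta(x_i^l,x_j^l)\subseteq S_i\cup S_j$ for some $i\ne j$ and all $l$.
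Then $\mu_Z(S_i\cup S_j)\le\mu_Z(S_i)=\mu_Z(S_j)$, which is impossible for distinct closed sets.
By Ramsey's theorem we may therefore fix $l$, write $x_i=x_i^l$, and assume that $\Delta(x_i,x_j)\not\subseteq S_i\cup S_j$ for all $i\ne j$.

We now select indices one after another.
Take two remaining indices $i,j$ and a line $y\in\Delta(x_i,x_j)\setminus(S_i\cup S_j)$.
Group the remaining indices $h$ by the entry $\tilde A[x_h,y]$.
One of $i,j$ lies outside a fixed largest group.
Select it together with $y$, and continue within that group.
After renumbering in the order of selection, we have lines $y_i\in P\setminus S_i$ with $y_i\in\Delta(x_i,x_j)\subseteq F_{ij}$ for all $j>i$.

Color a pair $i<j$ red if $y_j\in F_{ij}$, and blue otherwise.
Suppose that all pairs among some indices $1,\dots,m$ are blue, and let $1<h<j\le m$.
Then $y_h\notin\Delta(x_1,x_h)$ and $y_h\in\Delta(x_h,x_j)$, so $y_h\in\Delta(x_1,x_j)\subseteq F_{1j}$.
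Since $y_j\notin F_{1j}$, we obtain $y_j\notin\cl(\{y_2,\dots,y_{j-1}\})$.
The bound on chains gives $m\le K+1$.
By Ramsey's theorem there is a large set of indices all of whose pairs are red.
On it, the sets $\cl(S_i\cup\{y_i\})$ form the required good family.
\end{proof}

\section{Overall algorithm}\label{sec_overall}

Let the input have $n\ge2$ lines and budget $k_0\ge1$.
Throughout the recursion we fix
\[
\beta=\lceil n^{1/k_0}\rceil\qquad\text{and}\qquad\varepsilon=\frac1{2(n+1)^3}.
\]
An \emph{instance} $(A,P,U,k,K,\ell)$ consists of a submatrix $A$ of the input, sets $U\subseteq P\subseteq E(A)$, and integers $k,K,\ell$ with $\lambda_A(P)\le K$ and $|U|\le\beta^\ell$.
Its \emph{candidates} are the subsets of $U$ of size at most $k$.
A candidate $Y'$ \emph{dominates} $Y$ if it is no larger, costs no more, and satisfies $\tau(Y')\supseteq\tau(Y)$.
A family of candidates is \emph{representative} if every candidate is dominated by one of its members.
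To \emph{trim} a family is to keep one cheapest member of each size and type.

The procedure \textsc{Solve} (Algorithm~\ref{alg_solve}) computes a representative family with high probability.
It maintains a set $D$ of removed lines and a set $U'$ of lines that may still be chosen.
The procedure \textsc{Shrink} (Algorithm~\ref{alg_shrink}) reduces $U'$.
For an instance with $k,\ell\ge1$, they use the parameters
\begin{gather*}
K_1=2w(k+1)+K,\qquad K_2=4\cdot3^{K_1+1},\qquad K'=K_2+K,\\
q=2k(k+1)2^{t(K')}+K_2,\qquad\gamma=16(q+2K_2+1),\\
r=\min\{n,\ \lceil4\,t(K)\,s(K_1,q)\,(2\gamma\beta\ln n+1)\rceil\},\qquad
L=\lceil2(r+1)^2\ln((k+1)2^{t(K)}/\varepsilon)\rceil .
\end{gather*}

\begin{algorithm}[ht]
\caption{\textsc{Shrink}$(D,U')$, with $\lambda$ and $\mu_Z$ taken in $A[P\setminus D]$}\label{alg_shrink}
\KwIn{Disjoint sets $D,U'\subseteq U$ of the current instance}
\KwOut{A subset of $U'$}
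\While{true}{
Let $Z$ contain each line of $U'$ independently with probability $\min\{1,\gamma\ln n/\beta^{\ell-1}\}$.\;
\If{$|Z|\le2\gamma\beta\ln n$}{
\lIf{no set $C_{K_1}(u,u')$ with $u,u'\in U'$ contains $q$ lines of $U'$}{\Return $U'$}
Let $T$ consist of $q$ lines of $U'$ in one such set.\;
Let $X$ be the smallest minimizer of $\mu_Z$ among the supersets of $T$.\;
\If{$|X\cap U'|\le\beta^{\ell-1}$}{
Let $\cR:=\textsc{Solve}(A-D,X,X\cap U',k,K',\ell-1)$.\;
Update $U':=(U'\setminus X)\cup\bigcup\cR$.\;
}}}
\end{algorithm}

\begin{algorithm}[ht]
\caption{\textsc{Solve}$(A,P,U,k,K,\ell)$}\label{alg_solve}
\KwIn{An instance}
\KwOut{A trimmed family of candidates}
\lIf{$k=0$ or $\ell=0$}{\Return all candidates}
Let $\cR:=\{\emptyset\}$.\;
\For{$L$ independent trials}{
Let $D:=\emptyset$ and $U':=U$.\;
\Repeat{$e=\bot$}{
Update $U':=\textsc{Shrink}(D,U')$.\;
Draw $e$ uniformly from $U'\cup\{\bot\}$.\;
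\lIf{$e\ne\bot$}{move $e$ from $U'$ to $D$}
}
Let $\cR':=\textsc{Solve}(A-D,P\setminus D,U',k-1,K,\ell)$.\;
Add $Y\cup\{e\}$ to $\cR$ for all $Y\in\cR'$ and $e\in D$.\;
}
\Return $\cR$ after trimming it\;
\end{algorithm}

The recursive call in \textsc{Shrink} is a valid instance, because $\mu_Z(X)\le K_2$ implies $\lambda_{A-D}(X)\le K'$.
Below, $\tau$ always refers to $P$ in $A$.
Given $D$ and $U'$, we call $e\in U'$ \emph{relevant} if $\tau(D\cup Y)\ne\tau(D\cup Y\cup\{e\})$ for some candidate $Y\subseteq U'$.

\begin{lemma}\label{lem_shrink}
\begin{enumerate}[label=(\alph*)]
\item When \textsc{Shrink} returns, at most $r$ lines are relevant.
\item Each iteration returns or makes a recursive call with probability at least $1/4$.
\item Suppose that the recursive calls return representative families.
Then for each candidate $Y$ within the old set $U'$ there is a candidate $Y'$ within the new one that is no larger, costs no more, and satisfies $\tau(D\cup Y')\supseteq\tau(D\cup Y)$.
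\end{enumerate}
\end{lemma}

\begin{proof}
(a) Every relevant line lies in $R_{k+1}(B-D)$ for some test $B$.
If more than $r$ lines are relevant, then one test accounts for at least $4s(K_1,q)(|Z|+1)$ of them.
By Theorem~\ref{thm_width} and Lemma~\ref{lem_tree}(c), some set $X$ with $\lambda_{B-D}(X)\le2w(k+1)$ misses $Z$ and contains $s(K_1,q)$ lines of $U'$.
The matrix $\tilde B[P,P]-\tilde A[P,P]$ has rank at most $K$, so $\mu_Z(X\cap P)\le K_1$ in $A[P\setminus D]$.
By Lemma~\ref{lem_find}, the procedure would not have returned.

(b) If $Z$ is sampled with probability $1$, then it passes the size check, and the procedure returns because $q>K_2$.
Otherwise, by Markov's inequality, $Z$ is too large with probability at most $1/2$.

Consider the set $X$ and put $T'=T\cup(X\cap Z)$.
Then $X$ is the smallest set attaining $\kappa(T',Z\setminus X)$.
The function $\kappa(T',\cdot)$ is the rank function of a matroid.
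So some $Z_0\subseteq Z\setminus X$ with $|Z_0|\le K_2$ gives the same value, and $X$ is also the smallest set attaining $\kappa(T',Z_0)$.
Thus $X$ belongs to a family of at most $(n+1)^{q+2K_2}$ sets that does not depend on $Z$.
By Chernoff's bound, a fixed set with more than $\beta^{\ell-1}$ lines of $U'$ has at most $K_2$ lines of $Z$ with probability at most $n^{-\gamma/8}$.
By the union bound, $X$ is too large with probability at most $n^{-2}\le1/4$.

(c) In each update, replace $Y\cap X$ by a member of $\cR$ that dominates it in the recursive instance.
For every test $B$, the matrix $B-D-(Y\setminus X)$ is a context for $X$ in $A-D$.
Lemma~\ref{lem_exchange} gives the claim.
\end{proof}

\begin{lemma}\label{lem_correct}
\textsc{Solve} returns a representative family with probability at least $1-\varepsilon$.
\end{lemma}

\begin{proof}
We use induction on $k+\ell$, the cases $k=0$ and $\ell=0$ being clear.
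Fix a candidate $Y^\star$ that is not dominated by $\emptyset$.
Consider one trial, and assume for now that all recursive calls return representative families.
Call a draw \emph{special} if it is $\bot$ or a relevant line.
By Lemma~\ref{lem_shrink}(a), each draw has at most $r+1$ special outcomes, and they are equally likely.

Until the first special draw, the following hold:
\begin{enumerate}[label=(\roman*)]
\item $\tau(D\cup Y)=\tau(Y)$ for all candidates $Y\subseteq U'$;
\item some candidate within $U'$ dominates $Y^\star$.
\end{enumerate}
Drawing an irrelevant line preserves (i) by definition, and \textsc{Shrink} preserves (ii) by Lemma~\ref{lem_shrink}(c).
Since costs are nonnegative, an inclusion-wise minimal candidate $Y$ as in (ii) consists of relevant lines.
So drawing an irrelevant line preserves (ii) as well.
This set $Y$ is nonempty.
Hence, with probability at least $1/(r+1)$, the first special draw is a line $e$ of such a set.

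Suppose this happens.
Then, by the same arguments, the following hold until the next special draw:
\begin{enumerate}[label=(\roman*$'$)]
\item $\tau(D\cup Y)=\tau(Y\cup\{e\})$ for all $Y\subseteq U'$ with $|Y|\le k-1$;
\item for some such $Y$, the candidate $Y\cup\{e\}$ dominates $Y^\star$.
\end{enumerate}
With probability at least $1/(r+1)$, the next special draw is $\bot$.
In that case $\cR'$ contains a set $Y'$ that dominates the set $Y$ of (ii$'$) in the recursive instance.
For every test $B$, the matrix $B-D$ is a test of that instance.
So $\tau(D\cup Y')\supseteq\tau(D\cup Y)$, and by (i$'$) the candidate $Y'\cup\{e\}$ dominates $Y^\star$.

Each recursive call in \textsc{Shrink} makes $U'$ smaller, so a trial makes at most $n+1$ recursive calls.
Compare the trial with one in which every wrong answer is replaced by a correct one.
By induction, the two differ with probability at most $(n+1)\varepsilon$.
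So the trial finds a candidate that dominates $Y^\star$ with probability at least
\[
\frac1{(r+1)^2}-(n+1)\varepsilon\ge\frac1{2(r+1)^2}.
\]
It suffices to dominate one cheapest candidate of each size and type.
There are at most $(k+1)2^{t(K)}$ of these, and the choice of $L$ gives the claim.
\end{proof}

\begin{lemma}\label{lem_time}
$\textsc{Solve}(A,E,U,k_0,0,k_0)$ runs in expected time $f(k_0)\,n^{O(1)}$ for a computable function $f$.
\end{lemma}

\begin{proof}
Each recursive call lowers $k$ or $\ell$, so the depth is at most $2k_0$.
Hence all values of $K$, $q$ and $\gamma$ are bounded by a computable function of $k_0$.
All values of $L$ are at most $\bar L=f_1(k_0)\beta^2(\log_2n)^3$ for a computable $f_1$.

A call made by \textsc{Shrink} has $|X\cap U'|\ge q$, and it returns a family whose union has at most $q/2$ lines.
So within one trial the sizes $|X\cap U'|$ sum to at most $2|U|$.
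Give an instance the weight $|U|+1$.
Then the instances that it calls have at most $5\bar L$ times its weight in total.
Since $\beta^{k_0}\le2^{k_0}n$, the number of calls is at most
\[
2(n+1)(5\bar L)^{2k_0}\le f_2(k_0)\,n^5(\log_2n)^{6k_0}\le f_3(k_0)\,n^6
\]
for computable $f_2$ and $f_3$.
By Lemma~\ref{lem_shrink}(b), a trial performs $O(n)$ iterations of \textsc{Shrink} in expectation.
Apart from the recursion, the work consists of submodular minimizations and type computations.
Their total cost per call is a function of $k_0$ times a fixed polynomial in $n$.
\end{proof}

\begin{theorem}\label{thm_main}
Let $\cC$ be the class of totally unimodular, network, regular or graphic matrices.
There is a randomized algorithm for Problem~\ref{prob} whose running time is $f(k)$ times a fixed polynomial in the input size, where $f$ is computable.
Any set that it returns is a deletion set $Y\subseteq U$ with $|Y|\le k$.
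If such a set exists, then it returns a cheapest one with probability at least $2/3$.
\end{theorem}

\begin{proof}
If an entry lies outside $\{0,\pm1\}$, or outside $\{0,1\}$ for the binary classes, then its row or its column must be removed.
Branching on this choice leaves at most $2^k$ subproblems over $\FF_3$ or $\FF_2$.
Those with budget $0$ or fewer than two lines are solved directly.
For the others we call \textsc{Solve} as in Lemma~\ref{lem_time}.
The matrix itself is a test for $P=E$, so a representative family contains an optimal solution if one exists.
We verify all returned sets by a recognition algorithm and keep a cheapest deletion set.
Aborting runs that exceed ten times the bound on the expected time, and repeating a constant number of times, gives the stated guarantees by Lemmas~\ref{lem_correct} and~\ref{lem_time}.
\end{proof}

Transposing the input gives the same result for transposed network matrices and cographic matrices.

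\begin{corollary}\label{cor_ip}
Let $A$, $b$ and $c$ be integral, and suppose that $A$ can be made totally unimodular by removing at most $k$ columns, which need not be known.
Then $\max\{c^{\intercal}x: Ax\le b,\ x\text{ integral}\}$ can be solved exactly, in expected time $f(k)$ times a fixed polynomial in the input size, for a computable function $f$.
\end{corollary}

\begin{proof}
Repeat the algorithm of Theorem~\ref{thm_main}, with $U$ the set of columns, until it returns a deletion set $Y$.
Fixing the variables in $Y$ to integers leaves an integral polyhedron~\cite{HK}.
So it suffices to solve the mixed-integer program in which only these variables are integral, by Lenstra's algorithm~\cite{Len}, and then one totally unimodular program.
\end{proof}

\section{Discussion}\label{sec_disc}

We have shown that maximum totally unimodular, network, regular and graphic submatrices can be found in randomized fixed-parameter time.
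The result settles the order of growth in $n$, but the algorithm is not practical.
The function $f$ involves iterated Ramsey bounds, and we have not optimized the exponent.
It would be interesting to know whether time $2^{\mathrm{poly}(k)}n^{O(1)}$ is possible.
We also do not know how to derandomize the algorithm, because it never learns which lines are irrelevant.

Sections~\ref{sec_minimal}--\ref{sec_overall} use only three properties of the class: it has finitely many excluded minors, it can be recognized in polynomial time, and it satisfies Theorem~\ref{thm_critical}.
With other constants, they apply to every minor-closed class of matroids represented over a finite field that has these properties.

Finally, our parameter depends on the given matrix and can change under pivoting.
The affine TU-dimension of~\cite{BHWZ} and the circuit parameters of~\cite{Shi} measure the distance to total unimodularity in other ways.
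Extending the method to such measures is a natural next step.

\end{document}
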